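\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\theenumi}{\textnormal{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\title{Finite images of complete intersections}
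\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lazarsfeld answered a question of Remmert and Van de Ven by showing that a smooth image of projective space is a projective space. We solve the corresponding problem for every smooth complete intersection whose dimension is large compared with its degrees, and for very general hypersurfaces of degree $d$ and dimension at least $2d-1$. Each normal image is a finite quotient of a weighted complete intersection, and the map arises by writing defining equations as polynomials in other forms. The same holds for germs, which extends Gurjar's conjecture on smooth covers to a class of singular covers.
\end{abstract}

\medskip
{\footnotesize\noindent\textbf{AMS Mathematical Subject Classification 2020:}
Primary: 14M10; Secondary: 13A35, 14B05, 14E20, 14J70.}

\setcounter{tocdepth}{2}
\tableofcontents

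\section{Introduction}

This paper determines the varieties onto which a smooth complete intersection of large dimension can be mapped, and describes the maps in homogeneous coordinates. The target is only assumed to be normal and projective, and there is no assumption on the degree or the Galois group of the map.

Remmert and Van de Ven asked for the smooth images of $\PP^n$, and Lazarsfeld \cite{La} showed that $\PP^n$ is the only one of positive dimension. The same question has been studied for quadrics by Paranjape and Srinivas \cite{PS}, for rational homogeneous spaces by Hwang and Mok \cite{HwM} and Lau \cite{Lau}, and for toric varieties by Occhetta and Wi\'sniewski \cite{OW}. Its local form is Gurjar's conjecture \cite{Gu} that a normal finite image of a smooth germ is a quotient singularity. This was proved recently by Xu \cite{Xu}, and independently by Liu \cite{Liu}.

In each of these cases a group acts on the source with a dense orbit. A smooth hypersurface of degree and dimension at least three has no vector fields, and less is known about its images. There are bounds on degrees of maps, and results excluding endomorphisms \cite{ARV,Be}. Lee, Luo and Zhang \cite{LLZ} study the images of a very general hypersurface, and identify them with projective space under additional hypotheses on the target and on the degree of the map.

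Our main result, which is Theorem~\ref{thm:main} below, says the following. Let $X$ be a smooth complete intersection whose dimension exceeds an explicit bound in its degrees, and let $f\colon X\to Y$ be a surjective morphism to a normal projective variety of positive dimension. Then $f$ is the composite of two maps.
\begin{description}
\item[A substitution:] some of the equations of $X$ (possibly none) can be written as $G_i(F_1,\dots,F_s)$, and the forms $F_j$ map $X$ onto the weighted complete intersection $Y'$ with equations $G_i$.
\item[A quotient:] $Y=Y'/\Gamma$, where $\Gamma$ is a finite group acting freely in codimension one on the affine cone over $Y'$. This step is absent when $Y$ is smooth.
\end{description}
For example, a smooth hypersurface of prime degree and large dimension has no smooth images of positive dimension other than itself and projective space. The same is true of a very general hypersurface of degree $d\ge3$ and dimension $n\ge 2d-1$. We make no claim about hypersurfaces with $n<2d-1$.

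The framework of the proof is that of Xu \cite{Xu}. He studies a finite extension $R\subset S$ through the module $\End_R(S)$, and plays a splitting constructed in characteristic $p$ against an argument with inertia groups. His splitting uses the flatness of Frobenius on $S$, which holds only when $S$ is regular. The new point here is that flatness can be replaced by a condition on the annihilator of the equations of $S$ in $k[x]/(x_1^p,\dots,x_N^p)$, in a bounded range of degrees, and that this condition holds in large dimension.

We begin with examples and precise statements. Section~\ref{sect:ann} establishes the annihilator condition, and Section~\ref{sect:end} uses it to construct the splitting. Section~\ref{sect:fact} proves the factorisation theorems, and Section~\ref{sect:geom} applies them to hypersurfaces. Varieties are over $\CC$, and positive characteristic appears only in the proofs.

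\subsection{Motivating examples}

\subsubsection{A sextic over a double cover}

Take coordinates $z,x_1,\dots,x_{n+1}$, general forms $q_2,q_3,q_6$ in the $x_i$ of the indicated degrees, and put $F=z^3+zq_2+q_3$. The sextic $X=\{F^2+q_6=0\}$ is smooth, and
\[
[z,x]\longmapsto [F,x]
\]
maps it with degree three onto the smooth variety $\{y^2+q_6=0\}\subset\PP(3,1,\dots,1)$. So weighted projective spaces are needed even to describe smooth images.

\subsubsection{Singular images of a cubic}

For a general cubic form $q_3(x)$, the cubic $\{z^2x_1+q_3=0\}$ is smooth. Substituting $y=z^2$ maps it onto $\{yx_1+q_3=0\}\subset\PP(2,1,\dots,1)$, which is singular at $[1,0,\dots,0]$. Thus a hypersurface of prime degree may admit a nontrivial substitution if the target is allowed to be singular. One can also project the cubic to $\PP^n$ and then divide by any finite group, so quotients must appear in the answer.

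\subsubsection{The quadric surface}\label{sect:conifold}

Some lower bound on the dimension is necessary. Let $X=Y=\PP^1\times\PP^1$, and let $f$ have degree two on the first factor and be the identity on the second. Then $f^*\cO(1,2)=\cO(2,2)$, so the cone over the quadric surface maps finitely onto
\[
W=\Spec\bigoplus_{t\ge0}H^0\bigl(Y,\cO(t,2t)\bigr).
\]
The complement of the vertex in $W$ is smooth and simply connected, so $W$ has no nontrivial cover that is \'etale in codimension one. But $W$ is not a complete intersection, or even Gorenstein, since $\cO(-2,-2)$ is not a power of $\cO(1,2)$. Therefore Theorem~\ref{thm:local} below, which applies to smooth quadrics in five or more variables, fails in four.

\subsection{Images of complete intersections in homogeneous coordinates}

\subsubsection{Admissible complete intersections}

Throughout, $H=(H_1,\dots,H_c)$ is a regular sequence of forms in $x_1,\dots,x_N$ of degrees $d_1,\dots,d_c\ge2$, with $c\ge1$. It defines $X\subset\PP^{N-1}$, of dimension $n=N-1-c$. Set
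\[
M=\sum_{i=1}^c(2d_i+1)
\qquad\text{and}\qquad
D=\sum_{i=1}^c\binom{M+d_i-1}{d_i}.
\]
If $N\ge M$, choose disjoint sets of variables of sizes $2d_1+1,\dots,2d_c+1$. The \textbf{diagonal tuple} $H^0$ has as its $i$th member the sum of the $d_i$th powers of the variables in the $i$th set.

\begin{defin}
The complex tuple $H$ is \textbf{admissible} if $N\ge M$, and every polynomial with rational coefficients on the space of tuples which vanishes on the orbit $\GL_N(\CC)\cdot H$ also vanishes at $H^0$. A complete intersection is admissible if it is smooth and is defined by an admissible tuple.
\end{defin}

An admissible $X$ is a Fano variety of dimension at least three. We call $X$ \textbf{very general} if the coefficients of $H$ are algebraically independent over $\QQ$.

\begin{prop}\label{prop:admissible}
The following are admissible:
\begin{enumerate}
\item every smooth complete intersection with $n\ge D-2$, and in particular every smooth hypersurface of degree $d$ with $n\ge\binom{3d}{d}-2$;
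\item a very general complete intersection with $n\ge2(d_1+\dots+d_c)-1$;
\item the Fermat hypersurface of degree $d$ with $n\ge2d-1$.
\end{enumerate}
\end{prop}

This is proved in \S\ref{sect:existence}.

\subsubsection{The main results}

\begin{thm}\label{thm:main}
Let $X$ be an admissible complete intersection with homogeneous coordinate ring $S$. Let $f\colon X\to Y$ be a surjective morphism to a normal projective variety of positive dimension. Then there are forms $F_1,\dots,F_s$, generating a subring $R'\subset S$, with the following properties.
\begin{enumerate}
\item $R'$ is normal, $S$ is a finite free $R'$-module, and $\Spec R'$ is smooth away from its vertex.
\item The relations among the $F_j$ in $S$ are generated by a regular sequence $G_1,\dots,G_{c'}$ of weighted homogeneous polynomials without linear terms, where $0\le c'\le c$. The forms $G_i(F_1,\dots,F_s)$ are part of a minimal system of generators of the ideal of $X$.
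\item There is a finite group $\Gamma$ of graded automorphisms of $R'$, acting freely in codimension one on $\Spec R'$, such that $f$ is the composite
\[
X\longrightarrow \Proj R'\longrightarrow(\Proj R')/\Gamma\cong Y.
\]
\item If $Y$ is smooth, then $\Pic Y$ is generated by an ample line bundle $L$, and we may take $\Gamma=1$ and $R'=\bigoplus_{t\ge0}H^0(Y,L^t)$.
\end{enumerate}
\end{thm}

The second result is local, and requires no grading on the source, the target or the map.

\begin{thm}\label{thm:local}
Let $f\colon V\to W$ be a finite surjective morphism of normal varieties. Suppose that the tangent cone of $V$ at $v$ is the affine cone over an admissible complete intersection of codimension $c$. Then on suitable \'etale neighbourhoods of $v$ and $f(v)$ the map factorises as
\[
V\longrightarrow W'\longrightarrow W'/\Gamma=W.
\]
Here $V\to W'$ is flat, $\Gamma$ is a finite group acting freely in codimension one, and at the image of $v$ the variety $W'$ is either smooth or an isolated complete intersection singularity of embedding codimension at most $c$.
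\end{thm}

For hypersurfaces, Theorem~\ref{thm:main} gives the following classification.

\begin{thm}\label{thm:hyp}
Let $X=\{H=0\}\subset\PP^{n+1}$ be an admissible hypersurface of degree $d$. Let $f\colon X\to Y$ be a surjective morphism to a normal projective variety of positive dimension, and suppose that $f$ is not an isomorphism.
\begin{enumerate}
\item If $Y$ is smooth, then either $Y\cong\PP^n$, or $Y$ is a weighted hypersurface $\{G=0\}$ and $f$ is given by forms $F_j$ with $H=G(F_1,\dots,F_{n+2})$.
\item If $Y$ is smooth and $d$ is prime, then $Y\cong\PP^n$.
\item If $X$ is very general and $d\ge3$, then $Y$ is a finite quotient of a weighted projective space. If moreover $Y$ is smooth, then $Y\cong\PP^n$.
\end{enumerate}
\end{thm}

\section{Annihilators in truncated polynomial rings}\label{sect:ann}

In this section $k$ is an algebraically closed field of characteristic $p>0$. We recall a fact about Jordan blocks in \S\ref{sect:blocks}. We state the annihilator condition and check it for the diagonal tuple in \S\ref{sect:condition}, and then pass to admissible tuples.

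\subsection{Graded Jordan blocks}\label{sect:blocks}

A finite-dimensional graded module over $k[T]/(T^p)$, with $T$ of positive degree, is a direct sum of cyclic modules, which we call \textbf{blocks}. They are unique up to isomorphism. The free blocks are those of length $p$. The \textbf{centre} of a block is the average of its lowest and highest degrees.

The next lemma is well known. It belongs to the calculus of Jordan blocks that Han and Monsky \cite{HaM} apply to diagonal hypersurfaces. We include a proof since we need the grading.

\begin{lemma}\label{lem:blocks}
Let $1\le \ell_i\le p$ and $\sigma=\sum(\ell_i-1)$. Let $T$ act on $k[z_1,\dots,z_N]/(z_1^{\ell_1},\dots,z_N^{\ell_N})$ as multiplication by $z_1+\dots+z_N$, where $\deg z_i=1$. Then every block that is not free has centre $\sigma/2$.
\end{lemma}

\begin{proof}
Allow half-integer degrees, and write $J_\ell$ for the block of length $\ell$ and centre $0$, with $J_0=0$. Let $T$ act on tensor products as $T\otimes1+1\otimes T$. We claim that
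\begin{equation}\label{eq:CG}
J_2\otimes J_\ell\cong J_{\ell+1}\oplus J_{\ell-1}\qquad\text{for }1\le\ell\le p-1.
\end{equation}
Indeed, $k[z,w]/(z^\ell,w^2)$ is generated over $k[z+w]$ by $1$ and $w$. We have $(z+w)^\ell=\ell z^{\ell-1}w\ne0$ and $(z+w)^{\ell+1}=0$. So $1$ generates a block of the maximal length $\ell+1$, which splits off. The quotient has length $\ell-1$ and is generated by $w$. This proves \eqref{eq:CG}.

The module $J_2\otimes J_p$ is an extension of free modules, so it is free. By induction, every non-free block of $J_2^{\otimes\sigma}$ has centre $0$. By \eqref{eq:CG} again, $J_\ell$ is a summand of $J_2^{\otimes(\ell-1)}$ for $\ell\le p$. Hence $\bigotimes J_{\ell_i}$ is a summand of $J_2^{\otimes\sigma}$. Shifting degrees by $\sigma/2$ gives the lemma.
\end{proof}

\subsection{The annihilator condition}\label{sect:condition}

For a tuple $H$ of forms of degrees $d_1,\dots,d_c$ over $k$, set
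\[
A=k[x_1,\dots,x_N]/(x_1^p,\dots,x_N^p),\qquad
K(H)=\{a\in A\mid H_ia=0\text{ for all }i\}.
\]
Since $H_i^p=0$ in $A$, the ideal $K(H)$ contains $(H_1\cdots H_c)^{p-1}$, which has degree $\nu=(p-1)\sum d_i$.

\begin{defin}
Let $j\ge1$. We say that $H$ satisfies the \textbf{annihilator condition to order $j$} if it is a regular sequence, and multiplication by $(H_1\cdots H_c)^{p-1}$ gives isomorphisms
\[
\bigl(k[x]/(H)\bigr)_t\longrightarrow K(H)_{\nu+t}\qquad\text{for all integers }t<j.
\]
\end{defin}

In particular, $K(H)$ is then zero in degrees below $\nu$. The condition is invariant under $\GL_N(k)$. It is also open in $H$. Indeed, the regular sequences form an open set. Over that set the condition asks for the fibrewise exactness of finitely many complexes of vector bundles
\[
0\longrightarrow\bigl(k[x]/(H)\bigr)_t\longrightarrow A_{\nu+t}\longrightarrow\bigoplus_iA_{\nu+t+d_i}.
\]

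\begin{prop}\label{prop:diagonal}
Fix $j$. For all sufficiently large $p$, the diagonal tuple $H^0$ satisfies the annihilator condition to order $j$.
\end{prop}

\begin{proof}
First let $c=1$, $N=2d+1$ and $H=\sum x_i^d$. Since $N>2d$, all large $p$ satisfy $p>\max(d,j)$ and
\begin{equation}\label{eq:range}
d(p-1)+j\le N(p-d)/2.
\end{equation}
Sort the monomials of $A$ by their exponents modulo $d$, and put $z_i=x_i^d$. As a $k[H]$-module, $A$ is the direct sum of the modules
\[
x^a\cdot k[z_1,\dots,z_N]/(z_1^{\ell_1},\dots,z_N^{\ell_N}),\qquad 0\le a_i<d,
\]
where $a_i+d(\ell_i-1)$ is the largest integer below $p$ congruent to $a_i$ modulo $d$. That integer is at least $p-d$. By Lemma~\ref{lem:blocks}, the centre of a non-free block of this summand, in the grading of $A$, is
\[
\sum_i\Bigl(a_i+\frac{d(\ell_i-1)}2\Bigr)\ \ge\ \frac{N(p-d)}2\ \ge\ \nu+j.
\]

The kernel of $H$ on a block lies in its highest degree. So an element of $K(H)$ of degree below $\nu+j$ lies in the sum of the free blocks, and is a multiple of $H^{p-1}$. This proves surjectivity.

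A non-free block begins less than $d(p-1)/2$ below its centre, and so above degree $j$. Thus an element $a\in A$ of degree below $j$ also lies in the sum of the free blocks. If $H^{p-1}a=0$, then $a\in HA$. Since $A$ agrees with $k[x]$ in degrees below $p$, this proves injectivity.

In general, the map $k[x]/(H^0)\to K(H^0)$ is a tensor product. It has one factor of the kind just treated for each $H_i^0$, and one factor $k[x_l]\to k[x_l]/(x_l^p)$ for each unused variable. After the appropriate shift of its target, each factor is a map of non-negatively graded spaces that is bijective in degrees below $j$. So the same is true of the product.
\end{proof}

\subsection{Reduction of admissible tuples}

\begin{prop}\label{prop:reduction}
Let $H$ be admissible, let $j\ge1$, and let $Z\subset\CC$ be a finitely generated subring containing the coefficients of $H$. Then there are a prime $p$ and a homomorphism $Z\to k=\overline{\mathbb F}_p$ under which $H$ satisfies the annihilator condition to order $j$.
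\end{prop}

\begin{proof}
Let $\mathcal H$ be the affine space of tuples over $\ZZ$, and let $\mu\colon\GL_{N,Z}\to\mathcal H$ be the morphism $g\mapsto H\circ g$. The closure $\Sigma$ of its image is integral and flat over $\ZZ$. Its ideal consists of the integer polynomials vanishing on the complex orbit of $H$. So $H^0\in\Sigma(\ZZ)$, by admissibility.

By Chevalley's theorem, the image of $\mu$ contains a dense open subset $\Sigma^\circ\subset\Sigma$. The fibres of $\Sigma$ over $\Spec\ZZ$ have pure dimension $\dim\Sigma_\QQ$. For large $p$, the fibre of $\Sigma\setminus\Sigma^\circ$ has smaller dimension, so $\Sigma^\circ_k$ is dense in $\Sigma_k$.

Also for large $p$, the annihilator condition defines an open subset of $\Sigma_k$ containing $H^0$, by Proposition~\ref{prop:diagonal}. This subset therefore contains a $k$-point of $\Sigma^\circ$. A preimage of that point under $\mu$ consists of a homomorphism $Z\to k$ and an element of $\GL_N(k)$. Since the condition is $\GL_N(k)$-invariant, the homomorphism is as required.
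\end{proof}

\subsection{Existence of admissible complete intersections}\label{sect:existence}

Linear sections of a smooth hypersurface of large dimension vary freely. Results of this kind are due to Harris, Mazur and Pandharipande \cite{HMP} and, for systems of polynomials, to Kazhdan and Ziegler \cite{KZ}. We prove the explicit version that we use.

\begin{lemma}\label{lem:dominant}
Suppose that $X$ is smooth and $n\ge D-2$. Then the map $\rho\colon\varphi\mapsto H\circ\varphi$, from $\Hom(\CC^M,\CC^N)$ to the $D$-dimensional space of tuples in $M$ variables, is dominant.
\end{lemma}

\begin{proof}
Suppose not. Then every $\varphi$ is a critical point of $\lambda\circ\rho=\sum\lambda_i(H_i\circ\varphi)$ for some nonzero linear form $\lambda=(\lambda_i)$. Up to scale $\lambda$ varies in $\PP^{D-1}$. So there is one $\lambda$ whose critical locus has a component of codimension at most $D-1$.

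Let $d$ be the largest $d_i$ with $\lambda_i\ne0$, and put $Q(\varphi)=\sum_{d_i=d}\lambda_i(H_i\circ\varphi)$. The partial derivatives of $Q$ are the parts of degree $d-1$ of those of $\lambda\circ\rho$, so they vanish on the cone at infinity of that component. Thus the critical locus of $Q$ is a cone of codimension at most $D-1$.

Powers of linear forms span the forms of degree $d$. So we can choose a linear form $\ell$ on $\CC^M$ such that the numbers $a_i=\lambda_i(\ell^d)$, for $d_i=d$, are not all zero. On the $N$-dimensional space of maps $v\otimes\ell$, the function $Q$ restricts to $H'(v)=\sum a_iH_i(v)$. Hence the critical locus of $H'$ has dimension at least $N-D+1$, and $H'$ vanishes on it by Euler's formula.

Complete $H'$ to a system of $c$ equations of $X$, and cut this locus by the other $c-1$. We obtain a cone of dimension at least $N-D-c+2=n-D+3\ge1$, consisting of singular points of the affine cone over $X$. This contradicts the smoothness of $X$.
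\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:admissible}]
In each case $N\ge M$. The closure of the orbit of $H$ contains $H\circ g$ for every $N\times N$ matrix $g$, invertible or not. This gives (iii) directly, and gives (i) by Lemma~\ref{lem:dominant}. In case (ii), no nonzero rational polynomial vanishes at $H$.
\end{proof}

\section{Endomorphisms of finite extensions}\label{sect:end}

Let $(R,\n)\subset(S,\m)$ be a finite extension of Noetherian local rings with the same residue field, and let $r\colon S\to R$ be an $R$-linear retraction. Following \cite{Xu}, we consider
\[
E=\End_R(S)\qquad\text{and}\qquad\delta=\mathrm{id}_S-r\in E.
\]
We regard $E$ as an $S$-module by $(su)(a)=s\,u(a)$. The aim of this section is to show that, when the tangent cone of $S$ is admissible, either $S$ is free over $R$ or $\delta$ generates a free summand of $E$.

\subsection{A criterion for freeness}

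\begin{lemma}\label{lem:free}
If $\delta\in\m E$, then $S$ is free over $R$.
\end{lemma}

\begin{proof}
Every $u\in E$ equals $r\circ u+\delta\circ u$. The first term lies in $\Hom_R(S,R)$, and the second in $\m E$. By Nakayama's lemma, $\Hom_R(S,R)$ generates $E$ over $S$. So $\mathrm{id}_S=\sum s_iv_i$ with $s_i\in S$ and $v_i\in\Hom_R(S,R)$. Hence $S$ is projective over $R$, and therefore free.
\end{proof}

\subsection{Approximate splittings in positive characteristic}

\begin{prop}\label{prop:charp}
Let $k$ be algebraically closed of characteristic $p$. Let $P=k[[x_1,\dots,x_N]]$ and $S=P/I$, where $I=(h_1,\dots,h_c)$. Suppose that the lowest degree forms $H_i$ of the $h_i$ satisfy the annihilator condition to order $j$, and that $r(a^p)=r(a)^p$ for all $a\in S$. If $S$ is not free over $R$, then there is an $S$-linear map $E\to S/\m^j$ sending $\delta$ to $1$.
\end{prop}

\begin{proof}
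Put $h=h_1\cdots h_c$. Identify $A$ with $P/(x_1^p,\dots,x_N^p)$, and let $K\subset A$ be the annihilator of $I$. It is an $S$-module containing $h^{p-1}$.

\paragraph{Step 1: map $E$ to $K$.}
Write each $a\in P$ uniquely as $\sum a_\alpha^px^\alpha$ with $0\le\alpha_i<p$, and set $\kappa(a)=a_{(p-1,\dots,p-1)}$. The map $\kappa$ is additive, and $\kappa(b^pa)=b\kappa(a)$. Since $h^{p-1}h_i$ is divisible by $h_i^p$, each $g\in P$ gives a well-defined map
\[
\varphi_g\colon S\to S,\qquad\varphi_g(a)=\kappa(h^{p-1}ga),
\]
and $\varphi_g=0$ for $g\in I$. These are the maps of Fedder's criterion \cite{Fe}. For $u\in E$ define
\[
u_g(a)=\varphi_g\bigl(u(a^p)\bigr).
\]
For $t\in R$ we have $u((ta)^p)=t^pu(a^p)$, so $u_g\in E$. The element $u_g$ is additive in $u$ and in $g$. For $b\in P$ we have
\begin{equation}\label{eq:rules}
u_{b^pg}=b\,u_g,\qquad(bu)_g=u_{bg},\qquad\delta_g=\varphi_g(1)\,\delta.
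\end{equation}
The last identity holds because $\delta(a^p)=\delta(a)^p$.

By Lemma~\ref{lem:free}, there is an $S$-linear map $\lambda\colon E\to S/\m=k$ with $\lambda(\delta)=1$. Fix $u\in E$. By the first identity in \eqref{eq:rules}, the function $g\mapsto\lambda(u_g)^p$ is $k$-linear and vanishes on $(x_1^p,\dots,x_N^p)$. It also vanishes on $I$.

Let $\langle a,b\rangle$ be the coefficient of $(x_1\cdots x_N)^{p-1}$ in $ab$. This is a perfect pairing on $A$. So there is a unique $\Psi(u)\in A$ with
\[
\langle g,\Psi(u)\rangle=\lambda(u_g)^p\qquad\text{for all }g\in P,
\]
and $\Psi(u)$ lies in $K$. The second identity in \eqref{eq:rules} says that $\Psi\colon E\to K$ is $S$-linear. By the third, $\lambda(\delta_g)^p$ is the $p$th power of the constant term of $\kappa(h^{p-1}g)$, which is $\langle g,h^{p-1}\rangle$. Therefore $\Psi(\delta)=h^{p-1}$.

\paragraph{Step 2: map $K$ to $S/\m^j$.}
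We claim that each $w\in K$ satisfies
\[
w\equiv a\,h^{p-1}\pmod{A_{\ge\nu+j}}
\]
for some $a\in P$, and that the class of $a$ in $S/\m^j$ is determined by $w$.

The lowest degree part of $w$ lies in $K(H)$. If its degree is below $\nu+j$, then by the annihilator condition it equals $a_0(H_1\cdots H_c)^{p-1}$ for a form $a_0$. The element $w-a_0h^{p-1}$ lies in $K$ and has higher order. Repeating this proves existence.

For uniqueness, suppose that $ah^{p-1}\in A_{\ge\nu+j}$, and that the lowest form $a_0$ of $a$ has degree below $j$. Then $a_0(H_1\cdots H_c)^{p-1}=0$ in $A$, so $a_0\in(H)$. Subtracting an element of $I$ raises the order of $a$ without changing $ah^{p-1}\in A$. Repeating this shows that $a$ is zero in $S/\m^j$.

Thus $w\mapsto a$ is a well-defined $S$-linear map $K\to S/\m^j$ sending $h^{p-1}$ to $1$. Its composite with $\Psi$ is the required map.
\end{proof}

\subsection{Splittings in characteristic zero}

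Now let $R\subset S$ be a finite extension of local rings of closed points on normal complex varieties. Let $e$ be its degree, and take $r=e^{-1}\operatorname{Tr}$. For regular $S$, the counterpart of the next statement is \cite[Proposition~2.3]{Xu}.

\begin{prop}\label{prop:split}
Suppose that $\gr_\m S\cong\CC[x]/(H)$ with $H$ admissible. If $S$ is not free over $R$, then there is an $S$-linear map $\Phi\colon E\to S$ with $\Phi(\delta)=1$.
\end{prop}

\begin{proof}
Choose generators $u_0=\delta,u_1,\dots,u_l$ of $E$, and finitely many defining relations $\sum_ib_{ti}u_i=0$. The map $\Phi$ exists if and only if the linear system
\begin{equation}\label{eq:system}
b_{t0}+\sum_{i\ge1}b_{ti}\xi_i=0\qquad\text{for all }t
\end{equation}
has a solution in $S$. Suppose that it has none. By Krull's intersection theorem, applied to the cokernel of its matrix, it has no solution in $S/\m^j$ for some $j$. Fix such a $j$.

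Near its closed point, $\Spec S$ embeds in a smooth variety of dimension $N$ with local coordinates $x_i$ inducing the given generators of $\gr_\m S$. Its ideal there is generated by functions $h_i$ with lowest forms $H_i$. Choose $0\ne g\in R$ such that $S[1/g]$ is free over $R[1/g]$. Since $S$ is not free, we have $\dim_\CC S/\n S>e$.

Spread out these finitely many data over a finitely generated subring $Z\subset\CC$ containing $1/e$. We obtain a finite extension $R_Z\subset S_Z=P_Z/(h_1,\dots,h_c)$ of finitely generated flat $Z$-algebras. Here $P_Z$ is \'etale over $Z[x]$ and has a marked $Z$-point above the origin, whose ideals in $R_Z$ and $S_Z$ we still call $\n$ and $\m$. By generic freeness, after enlarging $Z$ we may assume the following.
\begin{enumerate}
\item The retraction $r$ and the $u_i$ are defined on $S_Z$, are $R_Z$-linear, and satisfy the chosen relations.
\item $S_Z[1/g]$ is free of rank $e$ over $R_Z[1/g]$, with trace $er$. The element $g$ is a nonzerodivisor on $S_Z$, and $S_Z/gS_Z$ is free over $Z$.
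\item $\n S_Z$ contains a power of $\m$, and $S_Z/\n S_Z$ is free over $Z$ of rank greater than $e$.
\item $S_Z/\m^j$ is free over $Z$, and \eqref{eq:system} has no solution in $(S_Z/\m^j)\otimes_Zk$ for any homomorphism from $Z$ to a field $k$.
\end{enumerate}
The last assertion is a condition on the ranks of two matrices over $Z$, and is arranged by inverting a minor.

Choose $Z\to k$ by Proposition~\ref{prop:reduction}. Let $R_k\subset S_k$ be the completions of the fibres at the marked point. Then $S_k=k[[x]]/(h_1,\dots,h_c)$, and it is finite over $R_k$ by (iii). By (ii), $g$ is a nonzerodivisor on $S_k$. The module $S_k$ has rank $e$ after inverting $g$, but it needs more than $e$ generators. So it is not free.

Every square matrix $U$ over a commutative ring of characteristic $p$ satisfies $\operatorname{tr}(U^p)=\operatorname{tr}(U)^p$, and $e^p=e$ in $k$. Hence $r(a^p)=r(a)^p$ holds in $S_k[1/g]$, and so in $S_k$.

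Proposition~\ref{prop:charp} now gives an $S_k$-linear map $\End_{R_k}(S_k)\to S_k/\m^j$ sending $\delta$ to $1$. Its values on $u_1,\dots,u_l$ solve \eqref{eq:system}, contrary to (iv).
\end{proof}

\section{Factorisation of finite maps}\label{sect:fact}

We use two classical theorems.
\begin{description}
\item[Purity] \cite[Expos\'e~X, Th\'eor\`eme~3.4]{SGA2}. A finite normal cover of a regular scheme that is \'etale in codimension one is \'etale. A finite \'etale cover of the punctured spectrum of a local complete intersection of dimension at least three extends to a finite \'etale cover of the whole spectrum.
\item[Flat descent] \cite{Av}. If $R'\to S$ is a flat local homomorphism of Noetherian local rings and $S$ is a complete intersection, then so are $R'$ and the closed fibre.
\end{description}

\subsection{The flat part of a finite extension}\label{sect:flat}

Let $R\subset S\subset B$ be finite extensions of local rings of closed points on normal complex varieties, with fields of fractions $K_R\subset K_S\subset K_B$. Suppose that $K_B/K_R$ is Galois, with group $\Pi$. Let $\Pi_0$ be the normal subgroup generated by the inertia groups of the height one primes of $B$, and set
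\[
R'=B^{\Pi_0},\qquad\Gamma=\Pi/\Pi_0.
\]
Then $R=(R')^\Gamma$, and $\Gamma$ acts freely in codimension one on $\Spec R'$.

\begin{prop}\label{prop:flat}
Suppose that $\gr_\m S$ is the homogeneous coordinate ring of an admissible complete intersection. Then $R'\subset S$, and $S$ is free over $R'$.
\end{prop}

Given Proposition~\ref{prop:split}, the argument is that of \cite[Proposition~3.1]{Xu}, with purity for complete intersections in place of purity for regular rings.

\begin{proof}
The ring $S$ is a complete intersection of dimension at least four. Its singularity is isolated, because the exceptional divisor of the blow up of $\m$ is smooth.

\paragraph{Step 1: $R'$ is contained in $S$.}
Let $\Pi_S\subset\Pi$ be the subgroup fixing $S$. The Galois extension $S\subset B^{\Pi_S\cap\Pi_0}$ has trivial inertia in codimension one. By both parts of purity it is \'etale. It is local with residue field $\CC$, so it is trivial. Thus $\Pi_S\subset\Pi_0$, and $R'\subset S$.

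We now replace $R$ by $R'$, and so assume that $\Pi=\Pi_0$.

\paragraph{Step 2: every $S$-linear map $\Phi\colon E\to S$ sends $\delta$ into $\m$.}
Extend $\Phi$ to a $K_B$-linear form on $K_B\otimes_SE=\Hom_{K_R}(K_S,K_B)$. For $\gamma\in\Pi$, let $b_\gamma$ be its value on $\gamma|_{K_S}$.

Let $\q\subset B$ be a prime of height one, and put $\p=\q\cap R$. Then $R_\p$ is a discrete valuation ring, so $S_\p$ has an $R_\p$-basis $a_1,\dots,a_e\in S$. View the dual basis $v_1,\dots,v_e$ as elements of $E_\p$. We have $\gamma|_{K_S}=\sum\gamma(a_i)v_i$, and therefore
\[
b_\gamma=\sum_i\gamma(a_i)\Phi(v_i),\qquad\text{where }\Phi(v_i)\in S_\p\subset B_\q.
\]
It follows that $b_\gamma\in B_\q$, and that $b_{\tau\gamma}-b_\gamma\in\q B_\q$ for every $\tau$ in the inertia group of $\q$.

This holds for all $\q$, so $b_\gamma\in B$ by normality. Since the inertia groups generate $\Pi$, all the $b_\gamma$ are congruent modulo the maximal ideal of $B$. The map $r$ is the average of the $\gamma|_{K_S}$, so
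\[
\Phi(\delta)=b_1-\frac1{|\Pi|}\sum_{\gamma\in\Pi}b_\gamma\in\m.
\]
By Proposition~\ref{prop:split}, $S$ is free over $R$.
\end{proof}

\subsection{The equations of a flat image}

The next lemma has a graded and a complete version. In the latter, read power series for polynomials throughout.

\begin{lemma}\label{lem:equations}
Let $S=\CC[x]/I$, where $I\subset(x)^2$ is generated by a regular sequence of $c$ forms. Let $R'\subset S$ be a graded subalgebra over which $S$ is finite and free, and let $F_1,\dots,F_s\in(x)$ represent a minimal system of generators of $R'$. Then $R'=\CC[y]/(G_1,\dots,G_{c'})$ for a regular sequence $G_i\in(y)^2$, and the $G_i(F)$ are linearly independent in $I/(x)I$. In particular, $c'\le c$.
\end{lemma}

\begin{proof}
By flat descent, $R'$ and the closed fibre are complete intersections. This gives the $G_i$, and comparing dimensions gives $s-c'=N-c$.

Consider the ideal $J=(y_1-F_1,\dots,y_s-F_s)+I$ of $\CC[x,y]$. Its quotient is $S$, so its height is $s+c=N+c'$. It contains the $G_i(y)$. Let $\bar J$ be its image in $R'[x]$. By flatness, $\bar J\otimes_{R'}\CC$ is the ideal of the closed fibre in $\CC[x]$. That fibre is a complete intersection of dimension zero, so its ideal is generated by $N$ elements.

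By Nakayama's lemma, $J$ is generated by the $G_i(y)$ together with $N$ further elements. The number of these generators equals the height of $J$. So the $G_i(y)$ are linearly independent in $J/(x,y)J$.

Since $G_i$ has no linear terms, $G_i(y)-G_i(F)\in(x,y)J$. Therefore the elements $G_i(F)\in I$ are independent modulo $(x,y)J$, and hence modulo $(x)I$.
\end{proof}

\subsection{Factorisation of germs and of cones}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The henselian local rings at $f(v)$ and $v$ form a finite extension of normal domains. Their normalisation in a Galois closure is a domain that is finite over a henselian ring, so it is local. These finite algebras, with the Galois action, descend to an \'etale neighbourhood of $f(v)$. This puts us in the situation of \S\ref{sect:flat}.

After shrinking the neighbourhood, Proposition~\ref{prop:flat} gives the factorisation. Regularity descends along faithfully flat maps, so $W'$ has at most an isolated singularity at the image of $v$. The remaining assertions follow from Lemma~\ref{lem:equations}, applied to the completions.
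\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $n\ge3$, the group $\Pic X$ is generated by $\cO(1)$. Let $L$ be an ample line bundle on $Y$. Then $f^*L\cong\cO(m)$ for some $m>0$, and $f$ is finite. Pullback embeds the normal domain
\[
R=\bigoplus_{t\ge0}H^0(Y,L^t)
\]
in $S$, placing the $t$th summand in degree $mt$. Some power of $L$ has no base points, so $S$ is finite over $R$, of degree $e$ say.

Let $B$ be the normalisation of $R$ in a Galois closure of this extension, with group $\Pi$. It is the normalisation of the quotient of the $e$-fold tensor power $S\otimes_R\dots\otimes_RS$ by a minimal prime, and $\Pi$ acts by permuting the factors. Minimal primes are homogeneous. So $B$ is non-negatively graded with $B_0=\CC$, it contains $S$ as a graded subring, and $\Pi$ preserves the grading. In particular, $\Spec B$ has a single point above the vertex of $\Spec R$.

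Apply Proposition~\ref{prop:flat} to the local rings at the vertices. It shows that the normal graded ring $R'=B^{\Pi_0}$ lies in $S$, and that $S$ is flat over $R'$ at the vertex. Since $S$ is a graded $R'$-module, it is free. As before, $\Spec R'$ is smooth away from its vertex. This proves (i), and Lemma~\ref{lem:equations} proves (ii).

The fixed locus of an element of $\Gamma=\Pi/\Pi_0$ is a cone. So the action is free in codimension one on all of $\Spec R'$, since it is so at the vertex. As $(R')^\Gamma=R$ and $\Proj R=Y$, this proves (iii).

Finally suppose that $Y$ is smooth. It is rationally connected, being an image of the Fano variety $X$. So it is simply connected, and $H^i(Y,\cO_Y)=0$ for $i>0$; see \cite[Chapters~4 and~5]{De}. Hence $\Pic Y=H^2(Y,\ZZ)$ is torsion free. It has rank one because $f^*$ is injective on rational cohomology. Take $L$ to be its ample generator.

The complement $U$ of the vertex in $\Spec R$ is the $\CC^*$-bundle associated with $L^{-1}$. The map $\pi_2(Y)=H_2(Y,\ZZ)\to\pi_1(\CC^*)$ is given by its first Chern class, and so is surjective. Therefore $U$ is simply connected. By purity, $\Spec R'\to\Spec R$ is \'etale over $U$. So $R'=R$, which proves (iv).
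\end{proof}

\section{Images of hypersurfaces}\label{sect:geom}

In this section we prove Theorem~\ref{thm:hyp}. We have $c=1$ and $N=n+2$, and Theorem~\ref{thm:main} leaves two possibilities. Either $R'$ is a polynomial ring, or
\begin{equation}\label{eq:decomp}
R'=\CC[y_1,\dots,y_N]/(G)\qquad\text{and}\qquad H=G(F_1,\dots,F_N),
\end{equation}
after scaling $G$.

In the second case the $F_i$ have no common zero in $\PP^{N-1}$, since such a point would lie on $X$. Every $y_i$ occurs in $G$, since otherwise $\Spec R'$ would be singular along an axis. As $G$ has no linear terms, it follows that $1\le\deg F_i\le d-1$. If all the $F_i$ are linear, then $R'=S$.

\subsection{Smooth images}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(i)} and \textup{(ii)}]
Take $R'$ as in Theorem~\ref{thm:main}(iv). Write $f^*L\cong\cO(m)$ and $\deg F_i=ma_i$. The action of $\CC^*$ with weights $a_i$ is free on the complement of the vertex in $\Spec R'$, since that complement is a $\CC^*$-bundle over $Y$. So a coordinate axis can lie in $\Spec R'$ only if its weight is $1$.

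If $R'$ is a polynomial ring, all the weights are therefore $1$, and $Y\cong\PP^n$. Otherwise we are in case \eqref{eq:decomp}. This proves (i).

Suppose that $d$ is prime and \eqref{eq:decomp} holds. With weights $a_i$, the polynomial $G$ has degree $d/m\ge2$. So $m=1$. If some $a_i>1$, then $G$ does not vanish on the $i$th axis, so it contains a monomial $y_i^t$ with $t\ge2$. This gives $d=ta_i$, which is impossible. So all the $F_i$ are linear, and $f$ is an isomorphism, contrary to our assumption. This proves (ii).
\end{proof}

\subsection{Very general hypersurfaces}

\begin{lemma}\label{lem:indecomposable}
Let $d\ge3$ and $N\ge2d+1$, and let $H$ be a very general form of degree $d$. Then in any expression \eqref{eq:decomp} all the $F_i$ are linear.
\end{lemma}

\begin{proof}
Fix degrees $1\le e_i\le d-1$, not all equal to $1$, and put $\alpha=\sum(e_i-1)\ge1$. Consider the pairs $(G,F)$ in which the $F_i$ are forms of degrees $e_i$ with no common zero, and $G$ has degree $d$ for the weights $e_i$. The map $(G,F)\mapsto G(F)$ is defined over $\QQ$. So it is enough to show that its differential is nowhere surjective.

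The image of the differential is the sum of $\CC[F]_d$ and the degree $d$ part of the ideal generated by the $(\partial_iG)(F)$. The ring $\CC[x]$ is free over $\CC[F]$. It has a homogeneous basis that contains $1$, and contains at least one element of each degree $1,\dots,\alpha$. Put $\mathcal M=\CC[y]/(\partial_1G,\dots,\partial_NG)$. The cokernel of the differential is then
\[
\bigoplus_{w}\mathcal M_{d-\deg w},
\]
where $w$ runs through the basis elements other than $1$.

If $\alpha\ge d$, the cokernel contains $\mathcal M_0=\CC$. So suppose that $\alpha\le d-1$. We show that $\mathcal M_{d-1}\ne0$.

Let $b$ be the number of indices with $e_i>1$. Then $b\le\alpha\le d-1$, and so $t=N-2b\ge3$. Set those $b$ variables equal to zero, and divide by the $b$ corresponding derivatives of $G$, which have positive degree. The result is a ring generated in degree one, of dimension at least $t$. Its part of degree $d-1$ has dimension at least
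\[
\binom{t+d-2}{d-1}\ \ge\ \binom{t+d-2}{2}\ >\ t+d-1,
\]
because $t\ge3$ and $d\ge3$. The remaining derivatives of $G$ have degree $d-1$, and there are only $N-b=t+b\le t+d-1$ of them. So they do not span this part, and $\mathcal M_{d-1}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(iii)}]
By Lemma~\ref{lem:indecomposable}, either $R'=S$ or $R'$ is a polynomial ring. A very general hypersurface of degree at least three and dimension at least two has no nontrivial projective automorphisms \cite{MM}. So if $R'=S$, then $\Gamma$ acts trivially on $X$, and $f$ is an isomorphism, which we have excluded.

Hence $R'$ is a polynomial ring, and $Y=(\Proj R')/\Gamma$ is a finite quotient of a weighted projective space. If $Y$ is smooth, choose $R'$ as in Theorem~\ref{thm:main}(iv). The proof of part (i) then gives $Y\cong\PP^n$.
\end{proof}

\end{document}
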